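\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
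\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Bounded cohomology of semisimple Lie groups]{On the finite dimensionality of the bounded cohomology of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the continuous bounded cohomology of a connected semisimple Lie group with finite center is finite dimensional in every degree and vanishes above the dimension $n$ of the symmetric space. For simple groups of real rank $r\geq2$, we establish Monod's isomorphism conjecture in all degrees $q\geq n-r+2$, and for $\SL_3(\bR)$ we establish it in all degrees. It follows that lattices in simple groups of rank $r$ have finite dimensional bounded cohomology below degree $2r$. The proof rests on a higher rank version of the hyperbolic center of mass of Cederbaum, Cortier, and Sakovich, which cuts every simplex into a bounded number of pieces, each lying near a flat.
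\end{abstract}

\maketitle

\section{Introduction}

The continuous cohomology $H^*_c(G)$ of a connected semisimple Lie group $G$ with finite center has been understood since the work of van Est: it is the algebra of invariant differential forms on the symmetric space $X=G/K$. In particular, it is finite dimensional and vanishes above the dimension $n$ of $X$. However, as soon as the cochains are required to be bounded, neither property is evident. A large simplex cannot be cut into small ones at bounded cost, and so the usual dimension arguments break down. A non-abelian free group, for example, has infinite dimensional bounded cohomology in degrees two and three.

Monod \cite[Problem A]{MonodICM} asked whether the \emph{comparison map}
\begin{align*}
H^q_{cb}(G)\longrightarrow H^q_c(G)
\end{align*}
is nevertheless an isomorphism, and the affirmative answer has become known as his isomorphism conjecture. Its most basic predictions are that $H^q_{cb}(G)$ is finite dimensional and that it vanishes for $q>n$. Carrasco and Rodriguez-Hertz \cite[Section 1.2]{CRH} recently singled out the corresponding finiteness question for lattices, in degrees up to the rank, as a weak form of the conjecture.

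In this paper, we prove both predictions for all $G$. If $G$ is simple of real rank $r\geq2$, we moreover show that the comparison map is an isomorphism for all $q\geq n-r+2$, see Theorem~\ref{thMain}. We deduce the full conjecture for $\SL_3(\bR)$ and the finiteness for lattices in all degrees below $2r$. Our approach is guided by what is known over the other local fields.\\

\paragraph*{\emph{Non-Archimedean groups}} Over a non-Archimedean local field, the continuous bounded cohomology of an algebraic group vanishes in all positive degrees. This was shown by Bucher and Monod \cite{BucherMonod} in rank one and by Monod \cite{MonodFlat} in general. They first replace arbitrary tuples of points in the building by 'flatmates', that is, by tuples contained in one apartment. Two apartments containing a given tuple are related by a group element fixing that tuple. The problem thus reduces to the stabilizer of an apartment, which is amenable. We borrow the idea of flatmates from these papers.\\

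\paragraph*{\emph{Real groups}} For Lie groups, the surjectivity question goes back to Dupont \cite{Dupont}. Hartnick and Ott \cite{HO12} settled it for Hermitian groups. In top degree it was settled by Lafont and Schmidt \cite{LS} and Bucher-Karlsson \cite{Bucher}, and for $q\geq n-r+2$ by Lafont and Wang \cite{LW}. Injectivity holds in degree two by Burger and Monod \cite{BurgerMonod} and in degree three for several families, including $\SL_m(\bR)$ \cite{MonodSL}. In degree four, it holds for $\SL_2(\bR)$ \cite{HO15} and for the isometry groups of real hyperbolic spaces \cite{BS}. We refer to \cite{BS} for a fuller list and to \cite{GCQ} for recent work on complex symplectic groups in degree four. For simple groups of higher rank, the literature we know contains no finiteness or vanishing result beyond degree four.

To produce flatmates in $X$, we use an idea from general relativity. Cederbaum, Cortier, and Sakovich \cite{CCS} define a center of mass in hyperbolic space by embedding that space into the light cone of Minkowski space and averaging there. The center is then the origin of the frame in which the resulting 'mass vector' is balanced. We carry this over to arbitrary $X$ and show that centers of mass with nearby weights always lie near a common flat, no matter how far apart they are.

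In contrast to the non-Archimedean case, a tuple in $X$ only lies \emph{near} a flat, and the flats near it are not related by its stabilizer. We overcome this by sorting the tuples according to the singular flats they follow. Each class of singular flats turns out to contribute a finite dimensional obstruction, governed by the ordinary cohomology of a Levi subgroup.

\begin{remark*}
For general $G$, we bound the dimension of the kernel of the comparison map in the remaining degrees, but we do \emph{not} determine this kernel, and we do not claim that it vanishes.
\end{remark*}

\subsection*{Notation and conventions}
All cohomology has trivial real coefficients. We write $o\in X$ for the point fixed by $K$ and $\fa\subset\fg$ for the Cartan subspace of a maximal flat through $o$. Each $x\in X$ has a Cartan involution $\theta_x$ and defines a Euclidean norm $\Vert\cdot\Vert_x$ on $\fg$ and on its exterior powers. We use the metric $d$ on $X$ induced by the Killing form, so that $d(e^\xi x,x)\leq\Vert\xi\Vert_x$. Tuples of points carry the maximum metric. A tuple lies \emph{within $R$} of a set if all of its entries do.

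Since $H^0_{cb}(G)=\bR$ and $H^1_{cb}(G)=0$, we fix a degree $q\geq2$ throughout. All tuples to which we apply geometric constructions have at most $q+1$ entries. The letter $C$ denotes constants that depend only on $G$, $q$, and the parameters of the statement being proved.

\subsection*{Structure of the paper}
Section~\ref{sect:summary} collects the standard facts we need. In Section~\ref{sect:CoM}, we define the center of mass and reduce the problem to tuples near a flat. In Section~\ref{sect:near}, we pass from tuples near a singular flat to tuples contained in its parallel set, and the latter are treated in Section~\ref{sect:on}. The main theorem and its consequences are proved in Section~\ref{sect:main}.

\section{Summary of results on cochains and flats}\label{sect:summary}

\subsection{Cochains}\label{subsec:cochains}
The space $H^q_c(G)$ is computed from continuous $G$-invariant functions on $G^{q+1}$ with the homogeneous coboundary $\delta$, and $H^q_{cb}(G)$ from the bounded ones. Neither changes when we divide by a compact normal subgroup, see \cite{BW,MonodBook}. We thus assume that $G$ has trivial center and no compact factors.

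A \emph{Lipschitz cochain} is a bounded, invariant, Lipschitz function on $X^{p+1}$. We also regard it as a function on $G^{p+1}$, identifying $g$ with $go$ where convenient. \emph{Smoothing} means right convolution in each variable with a smooth bi-$K$-invariant probability density supported in $\{g:d(go,o)\leq1\}$. It commutes with $\delta$ and turns bounded invariant Borel cochains into Lipschitz cochains. The prism operator is a homotopy between smoothing and the identity which preserves boundedness and continuity. Hence every bounded class has a Lipschitz representative, and bounded Borel primitives are as good as continuous ones.

We will use acyclic models in the following form. Suppose that finitely many points, labeled by symbols and including the entries of $\sigma$, are attached equivariantly to each tuple $\sigma$, compatibly with taking faces. A \emph{subdivision} is a chain map $\sS$ given in each degree by a fixed combination of tuples of symbols, with a single symbol in degree zero. As the complex of all tuples of symbols is acyclic, there is an operator $\sH$ of the same form with
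\begin{align}\label{eqHomotopy}
\partial\sH+\sH\partial=\sS-1.
\end{align}
The $\ell^1$-norms of $\sS\sigma$ and $\sH\sigma$ are bounded in terms of the combinatorics alone.

\subsection{Singular flats and parallel sets}\label{subsec:flats}
We refer to Eberlein \cite{Eberlein} for the following. Let $Z\subset\fa$ be an intersection of root hyperplanes, allowing $Z=\fa$ and $Z=0$. The translates $F$ of $\exp(Z)o$ by elements of $G$ are called \emph{singular flats}. They include points and maximal flats. Let $Z(F)\subset\fg$ be the algebra of transvections along $F$ and let $\fl(F)$ be its centralizer. We call $\ell(F):=\dim\fl(F)$ the \emph{type} of $F$. The algebra $\fl(F)$ determines $Z(F)$, as the split part of its center.

The union of the flats parallel to $F$ is a convex subspace
\begin{align*}
Y(F)=Y'\times Z(F),
\end{align*}
on which the centralizer of $Z(F)$ acts transitively. Projecting to $Y(F)$ and then to the second factor gives a $1$-Lipschitz map $a:X\to Z(F)$. Under $Z(F)$, we have the decomposition $\fg=\fl(F)\oplus\bigoplus_{\alpha\neq0}\fg_\alpha$. It is orthogonal at every point $x=(y,a)$ of $Y(F)$. Moreover, $\theta_x$ preserves $\fl(F)$ and maps $\fg_\alpha$ isometrically onto $\fg_{-\alpha}$, and
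\begin{align}\label{eqNorm}
\Vert\zeta\Vert_{(y,a)}=e^{-\alpha(a)}\Vert\zeta\Vert_{(y,0)}\quad\text{for }\zeta\in\fg_\alpha .
\end{align}
The norm of $\zeta\in\fl(F)$ does not depend on $a$.

Let $F$ have positive dimension, and let $\sigma=(x_i)$ be a tuple with $a_i:=a(x_i)$. We define its \emph{width} and, for $D\geq0$, its \emph{$D$-interior} by
\begin{align*}
\wid_F(\sigma)&:=\min_{\alpha\neq0}\big(\max_i\alpha(a_i)-\min_i\alpha(a_i)\big),\\
P_D(\sigma)&:=\big\{a\in Z(F):\alpha(a)\leq\max_i\alpha(a_i)-D\text{ for all }\alpha\neq0\big\}.
\end{align*}
If $\wid_F(\sigma)\geq(q+1)D$, then $P_D$ contains the average of the $a_i$. In this case, each $a_i$ is within $CD$ of $P_D$ by Hoffman's error bound for linear inequalities \cite{Hoffman}.

The kernels of the weights $\alpha\neq0$ are the \emph{walls} of $Z(F)$. Their centralizers are strictly larger than $\fl(F)$. Hence
\begin{align}\label{eqWall}
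\begin{gathered}
\text{a tuple within $R$ of $F$ and of width at most $W$}\\
\text{lies within $R+CW$ of a singular flat of larger type.}
\end{gathered}
\end{align}

We will also need the Riemannian mean of a tuple. It satisfies Jensen's inequality for convex functions, respects products, and is $1$-Lipschitz for the Wasserstein distance $W_1$, see Sturm \cite{Sturm}.

\begin{definition}
Let $\Sigma(\ell,R)$ and $\Sigma^+(\ell,R)$ be the sets of tuples within $R$ of some singular flat of type $\geq\ell$ and $>\ell$, respectively. Let $\cE(\ell,R)$ be the set of tuples that lie within $R$ of some $F$ of type $\ell$ and are contained in $Y(F)$. We denote by $\cV(\ell,R)\subset H^q_{cb}(G)$ the subspace of classes represented by a Lipschitz cocycle that vanishes on $\Sigma(\ell,R)$.
\end{definition}

All three sets of tuples are $G$-invariant and closed under taking faces.

\section{The center of mass in a symmetric space}\label{sect:CoM}

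\subsection{Balanced frames}
Let $I:\mathbb{H}^m\to\bR^{m,1}$ be the hyperboloid embedding. The center of a future timelike mass vector $\mathbf{P}$ is defined in \cite{CCS} as the point $\mathbf{z}$ with $I(\mathbf{z})\parallel\mathbf{P}$. Equivalently, $\mathbf{z}$ minimizes the energy $-\langle\mathbf{P},I(z)\rangle$ measured by the observer $z$. This second description makes sense in any rank.

Let $P=MAN$ be a minimal parabolic subgroup with $A=\exp\fa$, and let $v$ span the top exterior power of the Lie algebra of $N$. Let $V$ be the linear span of the orbit $Gv$. The lines in this orbit correspond to the chambers $\xi\in G/P$ at infinity. The weight $2\rho$ of $v$ is regular, and we call its Weyl conjugates the \emph{extremal weights}. Choose $v_1,\dots,v_J\in Gv$ spanning $V$, and embed $G$ into the cone of positive definite tensors by
\begin{align*}
\mathbf{I}(g):=\sum_{l=1}^J gv_l\otimes gv_l,\qquad E_g(z):=\tr_z\mathbf{I}(g)=\sum_{l=1}^J\Vert gv_l\Vert_z^2 .
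\end{align*}
Along a geodesic $e^{sH}z$ with $H\neq0$, the energy $E_g$ is a sum of terms $c_\beta e^{-2s\beta(H)}$. Here $\beta$ runs through all weights of $V$, every $c_\beta$ is positive, and $\beta(H)$ takes both signs. Thus $\log E_g$ is proper and has positive definite Hessian.

\begin{definition}\label{defCoM}
Let $g_0,\dots,g_p\in G$ and let $u$ be a point of the standard simplex $\Delta^p$. The \emph{center of mass} $\mathbf{z}(u)\in X$ is the unique minimum of $\sum_iu_i\log E_{g_i}$.
\end{definition}

The center is continuous and equivariant in the $g_i$, and it does not depend on those $g_i$ for which $u_i=0$. The \emph{mass tensor} $\mathbf{P}=\sum_iu_i\,\mathbf{I}(g_i)/E_{g_i}(\mathbf{z}(u))$ is balanced at $\mathbf{z}(u)$, in the sense that $z\mapsto\tr_z\mathbf{P}$ is minimal there. So $u_i$ is the fraction of the rest mass contributed by $g_i$.

\begin{remark}
Minimizing a norm along an orbit goes back to Kempf and Ness \cite{KN}, and the logarithmic weighting is that of Tyler's estimator \cite{Tyler}. Linear simplices of positive matrices were used by Savage \cite{Savage}, and barycenters of measures at infinity by Lafont and Schmidt \cite{LS}. These last two papers estimate the volume of the resulting simplices, which plays no role here.
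\end{remark}

\subsection{Centers with nearby weights}
Let $F$ be a maximal flat, $z\in F$, and $v'\in Gv$. The \emph{share} of a weight $\beta$ of $Z(F)$ in $v'$ at $z$ is $\Vert v'_\beta\Vert^2_z/\Vert v'\Vert^2_z$, where $v'_\beta$ is the corresponding component.

\begin{lemma}\label{lemShare}
There is $c_0>0$ such that some extremal weight always has share at least $c_0$. For each $c>0$, there is $R$ with the following property. If an extremal weight has share at least $c$ in $v'$ at two points $z,z'\in F$, then $z$ and $z'$ lie within $R$ of one maximal flat asymptotic to the chamber $\xi$ of $v'$.
\end{lemma}

\begin{proof}
By homogeneity, we may take $F=Ao$ and $z=o$. For extremal $\beta$, let $\xi_\beta^-$ be the chamber of $F$ corresponding to $-\beta$. Then $v'_\beta\neq0$ precisely when $\xi$ lies in the open Bruhat cell of chambers opposite to $\xi_\beta^-$. These cells cover the compact space $G/P$, which gives $c_0$. The chambers for which the share is at least $c$ form a compact subset of the cell. For them, the flat joining $\xi$ to $\xi^-_\beta$ passes within a bounded distance of $o$. This flat does not depend on the choice of $z\in F$.
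\end{proof}

\begin{lemma}\label{lemHelly}
For each $R$, there is $R'$ with the following property. If any two entries of a tuple lie within $R$ of a maximal flat asymptotic to a fixed chamber $\xi$, then the whole tuple lies within $R'$ of a maximal flat.
\end{lemma}

\begin{proof}
Let $\xi$ be the chamber fixed by $P$, and write the entries as $n_ia_io$ with $n_i\in N$, $a_i\in A$. The flats asymptotic to $\xi$ are the sets $nAo$. Call $n\in N$ \emph{$i$-bounded} if $a_i^{-1}na_i$ lies in a compact set depending only on $R$ and $G$. This set will be enlarged a fixed number of times. The hypothesis says that
\begin{align*}
n_i^{-1}n_j=\omega_{ij}\,\omega'_{ij}
\end{align*}
with $\omega_{ij}$ $i$-bounded and $\omega'_{ij}$ $j$-bounded. We may multiply all $n_i$ on the left by a common element, and each $n_i$ on the right by an $i$-bounded element. It suffices to reach $n_i=1$ for all $i$ in this way.

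Ordering the positive roots by height gives normal subgroups $N=N_1\supset N_2\supset\cdots$ whose successive quotients are the root spaces. Suppose that all $n_i$, $\omega_{ij}$, $\omega'_{ij}$ lie in $N_s$, and denote their images in $N_s/N_{s+1}=\fg_\alpha$ by $\nu_i$, $\mu_{ij}$, $\mu'_{ij}$. Put $r_i=e^{\alpha(\log a_i)}$. Then
\begin{align*}
\nu_j-\nu_i=\mu_{ij}+\mu'_{ij},\qquad\vert\mu_{ij}\vert\leq Cr_i,\qquad\vert\mu'_{ij}\vert\leq Cr_j .
\end{align*}
By a left multiplication, we make $\nu_i$ vanish for an index with minimal $r_i$. Then $\vert\nu_j\vert\leq Cr_j$ for all $j$, so we may multiply $n_j$ on the right by $\exp(-\nu_j)$ and absorb these factors into the $\omega$'s. Now all $\nu_j$ vanish. Therefore $\mu'_{ij}=-\mu_{ij}$, and $\exp\mu_{ij}$ is both $i$- and $j$-bounded. Replacing $\omega_{ij}$ and $\omega'_{ij}$ by $\omega_{ij}\exp(-\mu_{ij})$ and $\exp(\mu_{ij})\omega'_{ij}$ puts everything into $N_{s+1}$.
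\end{proof}

\begin{theorem}\label{thFlat}
There are $\varepsilon,R_*>0$, depending only on $G$ and $q$, such that the following holds for all $g_0,\dots,g_p\in G$ with $p\leq q$. If $u^0,\dots,u^q\in\Delta^p$ are within $\varepsilon$ of each other, then $\mathbf{z}(u^0),\dots,\mathbf{z}(u^q)$ lie within $R_*$ of a maximal flat.
\end{theorem}

\begin{proof}
Let $z=\mathbf{z}(u)$ and $z'=\mathbf{z}(u')=e^Hz$ lie on a maximal flat $F$, with $H\in Z(F)$. Define probability distributions on the set of pairs $(l,\beta)$ by
\begin{align*}
\pi_i(l,\beta):=\Vert(g_iv_l)_\beta\Vert_z^2\,/\,E_{g_i}(z),
\end{align*}
and define $\pi'_i$ in the same way at $z'$. Then $\pi_i'$ is proportional to $e^{-2\beta(H)}\pi_i$. Let $m_i$ and $m_i'$ be the expected values of $\beta$ under $\pi_i$ and $\pi_i'$. The balancing conditions in the directions tangent to $F$ read
\begin{align}\label{eqBalanced}
\sum_iu_im_i=0,\qquad\sum_iu'_im'_i=0 .
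\end{align}

The hyperplanes $\{\beta=\beta'\}$ cut $Z(F)$ into finitely many open cones, in each of which we fix a vector in advance. Let $H_*$ be the vector of a cone whose closure contains $H$. Order the weights so that $\beta_1(H_*)>\beta_2(H_*)>\cdots$. Then the ratio $\pi_i'/\pi_i$ is non-decreasing in this order. Hence the numbers $t_{ij}:=(\pi_i'-\pi_i)(\{\beta_j,\beta_{j+1},\dots\})$ are non-negative, and $2\max_jt_{ij}=\Vert\pi_i'-\pi_i\Vert_{\ell^1}$. Summation by parts gives
\begin{align*}
(m_i-m_i')(H_*)=\sum_{j\geq2}(\beta_{j-1}-\beta_j)(H_*)\,t_{ij}\geq C^{-1}\Vert\pi_i'-\pi_i\Vert_{\ell^1}.
\end{align*}
By \eqref{eqBalanced}, $\sum_iu_i(m_i-m_i')=\sum_i(u_i'-u_i)m_i'$. We conclude that
\begin{align}\label{eqTV}
\sum_iu_i\Vert\pi_i'-\pi_i\Vert_{\ell^1}\leq C\vert u-u'\vert,
\end{align}
where $C$ does not depend on the distance between $z$ and $z'$.

Now put $z_j=\mathbf{z}(u^j)$ and fix $i$ with $u^0_i\geq1/(q+1)$. For small $\varepsilon$, \eqref{eqTV} gives $\Vert\pi_i'-\pi_i\Vert_{\ell^1}\leq c_0/(4J)$ for every pair $z_j,z_k$. Choose $l$ with $\Vert g_iv_l\Vert_{z_0}^2\geq E_{g_i}(z_0)/J$. This ratio is a marginal of $\pi_i$ that does not depend on the flat, so $\Vert g_iv_l\Vert_{z_j}^2\geq E_{g_i}(z_j)/(2J)$ for all $j$.

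For a given pair $z=z_j$, $z'=z_k$,  Lemma~\ref{lemShare} then provides an extremal $\beta$ with $\pi_i(l,\beta)\geq c_0/(2J)$. Consequently $\pi_i'(l,\beta)\geq c_0/(4J)$, and $\beta$ has share at least $c_0/(4J)$ in $g_iv_l$ at both points. By Lemma~\ref{lemShare}, the pair lies near a maximal flat asymptotic to the chamber of $g_iv_l$. This chamber is the same for all pairs, so Lemma~\ref{lemHelly} applies.
\end{proof}

\begin{corollary}\label{corFlat}
If $\ell_*$ is the type of the maximal flats, then $\cV(\ell_*,R_*)=0$.
\end{corollary}

\begin{proof}
Subdivide the simplices $\Delta^p$, $p\leq q$, barycentrically a fixed number of times, until the mesh is less than $\varepsilon$. Sending each vertex $u$ to $\mathbf{z}(u)$ defines a subdivision $\sS$. By Theorem~\ref{thFlat}, all tuples in $\sS\sigma$ belong to $\Sigma(\ell_*,R_*)$. If the cocycle $c$ vanishes there, then \eqref{eqHomotopy} gives $c=-\delta(c\circ\sH)$, and $c\circ\sH$ is bounded.
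\end{proof}

\section{Tuples near a singular flat}\label{sect:near}

\subsection{Comparing parallel sets}
We first show that a wide tuple almost determines the parallel set near which it lies, and that it does so exponentially well in its interior.

\begin{lemma}\label{lemRigid}
For each $t>0$, there are $W$ and $C$ with the following properties. Let $\sigma=(x_i)$ lie within $t$ of each of the singular flats $F$ and $F'$, and suppose that $\wid_F(\sigma)\geq W$.
\begin{enumerate}[(a)]
\item We have $\ell(F')\leq\ell(F)$.
\item Assume that $\ell(F')=\ell(F)$, that $\sigma\subset Y(F)$, and that $\sigma$ lies within $\eta\leq t$ of $Y(F')$. Let $(\bar y,\bar a)$ be the Riemannian mean of $\sigma$. Then there is $g\in G$ with $\Ad(g)\fl(F)=\fl(F')$, hence $gY(F)=Y(F')$, such that
\begin{align*}
d(gx_i,x_i)\leq C\eta,\qquad d(gx,x)\leq C\eta e^{-D}
\end{align*}
for all $i$, all $D\geq0$, and all $x=(\bar y,a)$ with $a\in P_D(\sigma)$.
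\end{enumerate}
\end{lemma}

\begin{proof}
Projecting to $Y(F)$ and doubling $t$, we may assume $\sigma\subset Y(F)$ in (a) as well. Write $\fl=\fl(F)$, $\fl'=\fl(F')$, and $\fq=\bigoplus_{\alpha\neq0}\fg_\alpha$, with projections $\Pi$ onto $\fl$ and $Q$ onto $\fq$. Abbreviate $\Vert\cdot\Vert_a=\Vert\cdot\Vert_{(\bar y,a)}$. The constants $C$ below do not depend on $W$.

The points $x_i$, $(\bar y,a_i)$, and $(\bar y,\bar a)$ all lie within $3t$ of $F'$. Since the norm of $\zeta\in\fl'$ is constant along $F'$, its norms at all of these points agree up to a factor $C$. By \eqref{eqNorm},
\begin{align}\label{eqClose}
\Vert Q\zeta\Vert_{\bar a}\leq Ce^{-W/(q+1)}\max_i\Vert\zeta\Vert_{a_i}\leq Ce^{-W/(q+1)}\Vert\zeta\Vert_{\bar a}\quad\text{for }\zeta\in\fl'.
\end{align}
So $\Pi$ is injective on $\fl'$ when $W$ is large, which proves (a).

For (b), let $\mu_\alpha$ be the supremum of $\Vert\zeta_\alpha\Vert_{a_i}$ over all $i$ and all $\zeta\in\fl'$ with $\Vert\zeta\Vert_{\bar a}\leq1$. It is attained at an index $i$ that minimizes $\alpha(a_i)$. For this $i$, choose $x_i'\in Y(F')$ within $\eta$ of $x_i$. Then $\zeta^*:=\theta_{x_i'}\zeta$ lies in $\fl'$, has norm at most $C$, and differs from $\theta_{x_i}\zeta$ by at most $C\eta$ at $x_i$. As $\theta_{x_i}$ exchanges $\fg_{\pm\alpha}$, \eqref{eqNorm} gives
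\begin{align*}
\mu_\alpha\leq C\big(\sup\nolimits_\zeta\Vert\zeta^*_{-\alpha}\Vert_{a_i}+\eta\big)\leq C\big(e^{-W}\mu_{-\alpha}+\eta\big).
\end{align*}
The same holds with $\alpha$ and $-\alpha$ exchanged. Thus $\mu_\alpha\leq C\eta$ for large $W$.

Fix once and for all a unit element with centralizer $\fl(F'')$ in $Z(F'')$, for one flat $F''$ from each of the finitely many $G$-orbits of singular flats of positive dimension. Let $H'\in Z(F')$ be a translate of such an element. Then $\Vert[H',\nu]\Vert_{\bar a}\geq C^{-1}\operatorname{dist}_{\bar a}(\nu,\fl')$ for all $\nu\in\fg$. By \eqref{eqClose}, it follows for large $W$ that $\ad(\Pi H')$ is invertible on $\fq$, with inverse bounded by $C$ at $\bar a$. This operator preserves each $\fg_\alpha$, so the same bound holds at every $a$.

For $D_0>0$ and $W\geq(q+1)D_0$, consider the norm $\vert\xi\vert:=\sup\{\Vert\xi\Vert_a:a\in P_{D_0}\}$. It satisfies
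\begin{align*}
\vert[\xi,\zeta]\vert\leq C\vert\xi\vert\vert\zeta\vert,\qquad\vert\Pi H'\vert\leq C,\qquad\vert QH'\vert\leq C\eta e^{-D_0},
\end{align*}
with $C$ independent of $D_0$. For $\xi\in\fq$, we have
\begin{align*}
Q\Ad(e^{-\xi})H'=QH'+[\Pi H',\xi]+O\big(\vert\xi\vert\,\vert QH'\vert+\vert\xi\vert^2\big).
\end{align*}
We fix $D_0$ large in terms of $t$. The contraction principle then yields $\xi\in\fq$ with $\vert\xi\vert\leq C\eta e^{-D_0}$ and $H'':=\Ad(e^{-\xi})H'\in\fl$.

Since $H''$ is close to $\Pi H'$, the operator $\ad H''$ is injective on $\fq$. Its kernel $\Ad(e^{-\xi})\fl'$ thus lies in $\fl$, and equals $\fl$ because the dimensions agree. Each $a_i$ is within $CD_0$ of $P_{D_0}$, whence $\Vert\xi\Vert_{a_i}\leq C\eta$. As $\xi\in\fq$, \eqref{eqNorm} improves this to $\Vert\xi\Vert_a\leq C\eta e^{-D}$ on $P_D$. We take $g=e^\xi$.
\end{proof}

\subsection{Pushing tuples into the parallel set}

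\begin{proposition}\label{propPush}
Let $\ell<\dim\fg$ be a type and let $R>0$. There are $\varrho,t>0$ such that the class of every Lipschitz $q$-cocycle $c$ that vanishes on $\Sigma^+(\ell,t)\cup\cE(\ell,\varrho)$ lies in $\cV(\ell,R)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a subdivision.} We use the symbols $(i,\tau)$ with $i\in\tau\subset[p]:=\{0,\dots,p\}$, where $(i,\{i\})$ stands for the $i$-th entry itself. Call a tuple of symbols $(i_j,\tau_j)$ \emph{admissible} if the set of all $i_j$ is contained in every $\tau_j$.

The admissible tuples form an acyclic complex. Indeed, the prism operator joins the identity to the map $(i,\tau)\mapsto(i,[p])$ through admissible tuples, and every tuple of symbols $(i,[p])$ is admissible. Hence there is a subdivision $\sS$ consisting of admissible tuples. Let $B\geq1$ bound the norms of $\sS$ and $\sH$ in degrees up to $q$. It depends only on $q$.

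\emph{Step 2: the points.} Put $\varrho:=(2q+3)(R+1)$ and
\begin{align*}
\psi_F(x):=d(x,F)+2(q+1)\,d(x,Y(F)).
\end{align*}
A flat $F$ of type $\ell$ is a \emph{witness} of a tuple $\tau=(x_i)$ if $\psi_F(x_i)\leq\varrho$ for all $i$. In particular, $F$ is a witness of every tuple within $R+1$ of $F$. Write $\eta_F(\tau):=\max_id(x_i,Y(F))$.

The witnesses of $\tau$ form a compact set. If it is non-empty, choose a witness $F_\tau$ that minimizes $\eta_F(\tau)$. Let $D$ be a large constant, and let $W_0\geq(q+1)D$ exceed the width required by Lemma~\ref{lemRigid} for the parameter $2\varrho$. Call $\tau$ \emph{active} if it has a witness and $\wid_{F_\tau}(\tau)\geq W_0$.

For inactive $\tau$, set $x_{i,\tau}:=x_i$. For active $\tau$, let $\hat x_i=(y_i,a_i)$ be the projections of the entries to $Y(F_\tau)$, let $m=(\bar y,\bar a)$ be their mean, and set
\begin{align*}
x_{i,\tau}:=(\bar y,b_i),\qquad b_i\text{ the point of }P_D\text{ nearest to }a_i .
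\end{align*}
We make these choices, along with lifts of the new points to $G$, in a Borel manner for tuples in $G$ whose first entry is $1$, see \cite[Theorem 18.18]{Kechris}. We then extend them equivariantly.

We claim that $D$, and then $W_1$, can be chosen so that the following hold for \emph{every} witness $F$ of $\tau$. Here $a$ and $P_0$ refer to $F$.
\begin{enumerate}[(i)]
\item $\psi_F(x_{i,\tau})\leq\varrho$ and $d(x_{i,\tau},Y(F))\leq\eta_F(\tau)$.
\item $a(x_{i,\tau})\in P_0(\tau)$ and $d(x_{i,\tau},x_i)\leq3\varrho+CD$.
\item If $\wid_F(\tau)\geq W_1$, then $d(x_{i,\tau},Y(F))\leq\eta_F(\tau)/(2B)$.
\end{enumerate}
If $\tau$ is inactive, (i) and (ii) are trivial. By \eqref{eqWall}, such a $\tau$ lies within $\varrho+CW_0$ of a flat of larger type. Lemma~\ref{lemRigid}(a) then shows that $\wid_F(\tau)<W_1$ if $W_1$ is large, so that (iii) is void.

Let $\tau$ be active and put $\eta=\eta_F(\tau)$. By the choice of $F_\tau$, we have $d(x_i,\hat x_i)\leq\eta$. So $(\hat x_i)$ lies within $2\eta$ of $Y(F)$. Lemma~\ref{lemRigid}(b) provides $g$ with $gY(F_\tau)=Y(F)$ which moves each $\hat x_i$ by at most $C\eta$, and which moves $m$ and $x_{i,\tau}$ by at most $\kappa:=C\eta e^{-D}$. Thus $d(x_{i,\tau},Y(F))\leq\kappa$. For large $D$, this gives (iii) and the second part of (i).

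Denote the average over the entries by $\operatorname{av}$. Jensen's inequality yields
\begin{align*}
d(m,F)\leq\operatorname{av}d(x_j,F)+\eta\leq\varrho-2(q+1)\operatorname{av}d(x_j,Y(F))+\eta\leq\varrho-\eta .
\end{align*}
The points $gm$ and $gx_{i,\tau}$ lie on one flat parallel to $F$, so they have the same distance from $F$. Therefore $\psi_F(x_{i,\tau})\leq\varrho-\eta+(2q+4)\kappa\leq\varrho$ for large $D$.

Finally, $g$ matches the weights of $Z(F_\tau)$ with those of $Z(F)$. Hence $\alpha(a(x_{i,\tau}))\leq\max_j\alpha(a(x_j))-D+C\varrho$, which gives the first part of (ii) for large $D$. The second part follows from Hoffman's bound.

\emph{Step 3: iteration.} For a tuple $\sigma$ with witness $F$ and a constant $W_2$, define
\begin{align*}
\lambda_F(\sigma):=\begin{cases}0&\text{if }\wid_F(\sigma)\leq W_2,\\ \eta_F(\sigma)&\text{otherwise.}\end{cases}
\end{align*}
Let $\sigma'$ be any tuple of points attached to $\sigma$. By (i) and (ii), $F$ is a witness of $\sigma'$, and $\wid_F(\sigma')\leq\wid_F(\sigma)$ and $\lambda_F(\sigma')\leq\lambda_F(\sigma)$.

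Suppose in addition that $\sigma'$ is admissible, and let $\tau_0$ be the face of $\sigma$ spanned by the indices $i_j$. If $\wid_F(\tau_0)\geq W_1$, then (iii) applies to every $\tau_j\supset\tau_0$. Otherwise, (ii) gives $\wid_F(\sigma')\leq W_1+C(\varrho+D)$, and we take $W_2$ larger than this. In both cases,
\begin{align}\label{eqContract}
\lambda_F(\sigma')\leq\lambda_F(\sigma)/(2B).
\end{align}
By Lemma~\ref{lemRigid}(a), we may also take $W_2$ so large that $\wid_F(\sigma)\leq W_2$ whenever $\sigma\in\Sigma^+(\ell,R+1)$ has $F$ as a witness.

By \eqref{eqWall}, we can now choose $t\geq R+1$ such that every tuple with a witness $F$ and $\wid_F\leq W_2$ belongs to $\Sigma^+(\ell,t)$. The projection to $Y(F)$ of a tuple with witness $F$ belongs to $\cE(\ell,\varrho)$. The hypotheses on $c$ thus give $\vert c(\sigma)\vert\leq\operatorname{Lip}(c)\,\lambda_F(\sigma)$. With \eqref{eqContract}, we obtain
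\begin{align*}
\vert c(\sS^j\sigma)\vert\leq2^{-j}\operatorname{Lip}(c)\lambda_F(\sigma),\qquad\vert c(\sH\sS^j\sigma)\vert\leq2^{-j}B\operatorname{Lip}(c)\lambda_F(\sigma)
\end{align*}
in degrees $q$ and $q-1$, respectively.

Set $b(\sigma):=-\sum_{j\geq0}c(\sH\sS^j\sigma)$ if $\sigma$ has a witness, and $b(\sigma):=0$ otherwise. This is a bounded invariant Borel cochain. By \eqref{eqHomotopy}, $\delta b=c$ on all tuples that have a witness. On $\Sigma^+(\ell,R+1)$, both $b$ and $c$ vanish. So $c-\delta b$ vanishes on $\Sigma(\ell,R+1)$, and its smoothing vanishes on $\Sigma(\ell,R)$.
\end{proof}

\section{Tuples in a parallel set}\label{sect:on}

Let $Z\subset\fa$ be an intersection of root hyperplanes with $k=\dim Z\geq1$. Let $L$ be its centralizer in $G$, let $Y_Z=Lo=Y'\times Z$, and let $\mathcal{W}_Z=N_G(Z)/L$, a finite group. For a subspace $U\subset Z$, write $\varrho_U(\sigma)$ for the diameter of the image of a tuple $\sigma\subset Y_Z$ in $Y_Z/U$, and put $\cT(U,s):=\{\varrho_U\leq s\}$.

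\begin{definition}
The complex $\cA(U)$ consists of the $L$-invariant functions on tuples in $Y_Z$ which are bounded and Lipschitz on $\cT(U,s)$ for each $s$. For a non-empty finite family $\cH$ of subspaces, we put $\cA(\cH):=\bigcap_{H\in\cH}\cA(H)$. Finally, if $\cH_Z$ is the set of walls of $Z$, we define
\begin{align*}
\cQ_Z:=\cA(\cH_Z)/\cA(Z).
\end{align*}
\end{definition}

The group $\mathcal{W}_Z$ acts on $\cQ_Z$. Note that $\cA(U)\subset\cA(U')$ if $U'\subset U$.

\begin{lemma}\label{lemModel}
The cohomology of $\cA(U)$ is the space of $L$-invariant forms on $Y_Z/U$. The space $H^{q-1}(\cQ_Z)$ is finite dimensional, and it vanishes if $q>\dim Y_Z+k$.
\end{lemma}

\begin{proof}
The first statement follows from the usual averaging argument for an amenable normal subgroup, compare \cite{MonodBook}. Fix an invariant mean on the abelian group $U$. For $f\in\cA(U)$, average $f(e^{u_0}x_0,\dots,e^{u_p}x_p)$ successively over $u_p,\dots,u_0$. The group $\exp U$ is central in $L$ and acts trivially on $Y_Z/U$. So this operation is a chain map of $\cA(U)$, and the averaged prism operator is a homotopy between it and the identity.

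It projects $\cA(U)$ onto the invariant, locally Lipschitz cochains on $Y_Z/U$. By smoothing, these compute $H^*_c(L/\exp U)$, and van Est's theorem applies \cite{BW}.

Next, let $\cH$ be a family of at least two hyperplanes in a subspace of $Z$ of dimension $j$. Pick $H\in\cH$, and set $\cH'=\cH\setminus\{H\}$ and $\cH''=\{H\cap H':H'\in\cH'\}$. We claim that the sequence
\begin{align}\label{eqMV}
0\to\cA(\cH)\to\cA(\cH')\oplus\cA(H)\to\cA(\cH'')\to0
\end{align}
is exact. Only surjectivity is in question. Put $\varrho'=\min_{H'\in\cH'}\varrho_{H'}$. Choose an invariant Lipschitz cutoff $\chi$ equal to $1$ where $\varrho_H\leq\varrho'$ and to $0$ where $\varrho_H\geq\varrho'+1$. Since $\varrho_{H\cap H'}\leq C(\varrho_H+\varrho_{H'})$, each $f\in\cA(\cH'')$ satisfies $\chi f\in\cA(\cH')$ and $(1-\chi)f\in\cA(H)$. This proves the claim.

For a single hyperplane, the cohomology is finite dimensional and vanishes above degree $\dim Y_Z$. Induction on $j$ and on the size of $\cH$, using \eqref{eqMV}, shows that $H^*(\cA(\cH))$ is finite dimensional and vanishes above degree $\dim Y_Z+j-1$. We take $\cH=\cH_Z$ and conclude with the long exact sequence of the quotient $\cQ_Z$.
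\end{proof}

For a type $\ell<\dim\fg$, define
\begin{align}\label{eqdl}
d_\ell:=\sum_Z\dim H^{q-1}(\cQ_Z)^{\mathcal{W}_Z},
\end{align}
where $Z$ runs through representatives of the conjugacy classes of type $\ell$.

\begin{proposition}\label{propObstruction}
For all $\varrho,t>0$, there is $t'\geq t$ with the following property. The space of Lipschitz $q$-cocycles vanishing on $\Sigma^+(\ell,t')$ has a subspace of codimension at most $d_\ell$, each element of which is boundedly cohomologous to a Lipschitz cocycle vanishing on $\Sigma^+(\ell,t)\cup\cE(\ell,\varrho)$.
\end{proposition}

\begin{proof}
Let $W$ be given by Lemma~\ref{lemRigid} for the parameter $\max(\varrho,t)+1$. Choose $t'\geq t$ so large that, for each $Z$ in \eqref{eqdl}, every tuple in $\cT(Z,2\varrho)$ of width less than $W$ lies in $\cT(H,t')$ for some wall $H$. Let $c$ vanish on $\Sigma^+(\ell,t')$. Then its restriction to $Y_Z$ vanishes on $\cT(H,t')$ for every wall $H$.

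\emph{Step 1: the obstruction.} Let $\sS$ now be barycentric subdivision in $Y_Z$, using Riemannian means. It multiplies each $\varrho_U$ by a factor of at most $q/(q+1)$, and $\sH$ does not increase $\varrho_U$. Hence
\begin{align*}
b(\sigma):=-\sum_{j\geq0}c(\sH\sS^j\sigma)
\end{align*}
is a finite sum, and the number of non-zero terms is bounded on each $\cT(H,s)$. So $b$ lies in $\cA(\cH_Z)$, is $N_G(Z)$-invariant, and vanishes on each $\cT(H,t')$. By \eqref{eqHomotopy}, $\delta b=c\in\cA(Z)$. Thus $b$ defines a class in $H^{q-1}(\cQ_Z)^{\mathcal{W}_Z}$, which depends linearly on $c$. From now on, we assume that these classes vanish for all $Z$. This condition has codimension at most $d_\ell$.

\emph{Step 2: a primitive on $Y_Z$.} We have $b=\delta f+f'$ with $f\in\cA(\cH_Z)$ and $f'\in\cA(Z)$. After averaging over $\mathcal{W}_Z$, both are $N_G(Z)$-invariant. Let $\chi$ be an invariant Lipschitz cutoff equal to $1$ where $\min_H\varrho_H\leq t'$ and to $0$ where $\min_H\varrho_H\geq t'+1$. Then
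\begin{align*}
e_Z:=f'+\delta(\chi f)\in\cA(Z)
\end{align*}
satisfies $\delta e_Z=c$. It equals $b=0$ on each $\cT(H,t')$.

\emph{Step 3: extension to $X$.} Suppose that $\sigma\subset Y(F)$ lies within $\varrho$ of $F$, where $Z(F)=\Ad(h)Z$ with $h\in G$. Put $e_F(\sigma):=e_Z(h^{-1}\sigma)$. By $N_G(Z)$-invariance, this does not depend on $h$. If $e_F(\sigma)\neq0$, then $\wid_F(\sigma)\geq W$.

Let $(F',\sigma')$ be a second such pair, with $\eta:=d(\sigma,\sigma')\leq1$. We claim that
\begin{align}\label{eqLip}
\vert e_F(\sigma)-e_{F'}(\sigma')\vert\leq C'\eta,
\end{align}
where $C'$ may depend on $c$. By symmetry, we may assume $e_F(\sigma)\neq0$. Lemma~\ref{lemRigid}(b) gives $g$ with $\Ad(g)Z(F)=Z(F')$ and $d(g\sigma,\sigma')\leq C\eta$. In particular, $F$ and $F'$ belong to the same $Z$. Then \eqref{eqLip} follows from the Lipschitz bound for $e_Z$ on $\cT(Z,2\varrho)$.

Taking $\eta=0$, we see that the $e_F$ define a single bounded invariant function $e$ on $\cE(\ell,\varrho)$, which is Lipschitz by \eqref{eqLip}. By Lemma~\ref{lemRigid}(a), $e$ vanishes on the tuples that belong to $\Sigma^+(\ell,t+1)$. It therefore remains Lipschitz when extended by zero to $\Sigma^+(\ell,t)$. McShane's formula $\inf_{\sigma'}(e(\sigma')+\operatorname{Lip}(e)\,d(\sigma,\sigma'))$, followed by truncation, extends $e$ to a Lipschitz cochain on $X$. The cocycle $c-\delta e$ vanishes on $\Sigma^+(\ell,t)\cup\cE(\ell,\varrho)$.
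\end{proof}

\section{The comparison map}\label{sect:main}

\begin{theorem}\label{thMain}
Let $G$ be a connected semisimple Lie group with finite center, and let $n$ be the dimension of its symmetric space.
\begin{enumerate}[(a)]
\item The space $H^q_{cb}(G)$ is finite dimensional for every $q$, and its canonical seminorm is a norm.
\item We have $H^q_{cb}(G)=0$ for $q>n$.
\item If $G$ is simple of real rank $r\geq2$, then the comparison map is an isomorphism for all $q\geq n-r+2$.
\end{enumerate}
More precisely, for $q\geq2$,
\begin{align}\label{eqBound}
\dim\ker\big(H^q_{cb}(G)\to H^q_c(G)\big)\leq\sum_{Z\neq0}\dim H^{q-1}(\cQ_Z)^{\mathcal{W}_Z},
\end{align}
where $Z$ runs through the conjugacy classes of non-zero intersections of root hyperplanes.
\end{theorem}

\begin{proof}
List the types as $\dim\fg=\ell_0>\ell_1>\dots>\ell_s=\ell_*$, so that $\Sigma^+(\ell_j,t)=\Sigma(\ell_{j-1},t)$. We choose radii from the top down, starting with $R_s:=R_*$. Given $R_j$, take $\varrho$ and $t$ from Proposition~\ref{propPush}, and let $R_{j-1}$ be the number $t'$ from Proposition~\ref{propObstruction}. Write $\cV_j=\cV(\ell_j,R_j)$. By these two propositions, $\cV_j\cap\cV_{j-1}$ has codimension at most $d_{\ell_j}$ in $\cV_{j-1}$. Since $\cV_s=0$ by Corollary~\ref{corFlat}, we get $\dim\cV_0\leq\sum_jd_{\ell_j}$.

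The kernel of the comparison map is contained in $\cV_0$. Indeed, after smoothing, an element of the kernel is represented by a Lipschitz cocycle $c=\delta b$, with $b$ smooth and invariant on $X^q$. Let $\chi$ be an invariant Lipschitz cutoff that equals $1$ on tuples of diameter at most $2R_0$ and is supported on tuples of bounded diameter. As $G$ acts cocompactly on such tuples, $\chi b$ is a Lipschitz cochain. The cocycle $c-\delta(\chi b)$ vanishes on $\Sigma(\ell_0,R_0)$. This proves \eqref{eqBound}.

Finite dimensionality now follows from Lemma~\ref{lemModel} and van Est's theorem. A bounded operator between Banach spaces whose image has finite codimension has closed image. So the bounded coboundaries form a closed subspace, and (a) is proved.

By Lemma~\ref{lemModel}, the comparison map is injective if $q>\dim Y_Z+\dim Z$ for all $Z\neq0$. Up to conjugacy, a subspace $Z$ of dimension $k$ is the common kernel of all simple roots except $k$ of them. The difference $n-\dim Y_Z$ is at least the number of positive roots that do not vanish on $Z$. This number is at least $k$. Hence the comparison map is injective for $q>n$, which gives (b).

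If $G$ is simple, fix one of these $k$ simple roots. Summing the simple roots along the path in the Dynkin diagram from this root to any node gives $r$ distinct roots that do not vanish on $Z$. Together with the other $k-1$ simple roots, they show that $\dim Y_Z+k\leq n-r+1$. This proves injectivity in (c).

Surjectivity for $q\geq n-r+2$ is the main theorem of Lafont and Wang \cite{LW}, unless $G$ is locally isomorphic to $\SL_3(\bR)$ or $\SL_4(\bR)$. For these two groups, the only non-zero continuous cohomology in this range is in degree $n$. It consists of bounded classes by \cite{Bucher} and \cite{LS}, respectively.
\end{proof}

For small groups, the right hand side of \eqref{eqBound} can be evaluated by hand.

\begin{corollary}\label{corSL3}
The comparison map of $\SL_3(\bR)$ is an isomorphism in every degree. Thus $H^q_{cb}(\SL_3(\bR))$ equals $\bR$ for $q\in\{0,5\}$ and vanishes otherwise.
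\end{corollary}

\begin{proof}
The continuous cohomology is $\bR$ in degrees $0$ and $5$ and zero otherwise, and the volume class is bounded \cite{Bucher}. Injectivity holds for $q=2$ by \cite{BurgerMonod} and for $q=3$ by \cite{MonodSL}. For $q\geq4$, we show that both terms in \eqref{eqBound} vanish.

If $Z$ is a line, then $L\cong\mathrm{GL}_2(\bR)$ and $Y_Z=\mathbb{H}^2\times\bR$. The group $L$ contains elements that reverse the orientation of $\mathbb{H}^2$. So $\cA(0)$ has cohomology only in degrees $0$ and $1$, and $\cA(Z)$ only in degree $0$. Hence $H^{q-1}(\cQ_Z)=0$.

If $Z=\fa$, there are three walls $H_1,H_2,H_3$, permuted by $\mathcal{W}_Z=S_3$. Consider the equivariant sequence
\begin{align*}
0\to\cA(\cH_Z)\to\bigoplus_{i=1}^3\cA(H_i)\to\cA(0)\otimes(\bR^3/\bR)\to0,
\end{align*}
where $\bR\subset\bR^3$ is the diagonal. To see that it is exact on the right, take a Lipschitz partition of unity with $\chi_j$ supported where $\varrho_{H_j}\leq\min_i\varrho_{H_i}+1$. For $f_1,f_2,f_3\in\cA(0)$, we then have $f_i-\sum_j\chi_jf_j\in\cA(H_i)$.

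By Lemma~\ref{lemModel}, $\cA(\fa)$ has cohomology only in degree $0$, each $\cA(H_i)$ only in degrees $0$ and $1$, and $H^*(\cA(0))=\Lambda^*\fa^*$. Therefore $H^{q-1}(\cQ_\fa)=\Lambda^{q-2}\fa^*\otimes(\bR^3/\bR)$ for $q\geq4$. This vanishes for $q>4$. For $q=4$, it is the irreducible two-dimensional representation of $S_3$, which has no invariant vectors.
\end{proof}

\begin{corollary}\label{corLattice}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite center and real rank $r$. Then $H^q_b(\Gamma)$ is finite dimensional for all $q<2r$. Moreover, every connected Lie group has finite dimensional continuous bounded cohomology in each degree.
\end{corollary}

\begin{proof}
Finite central extensions do not affect bounded cohomology. So we may assume that $\Gamma$ is a lattice in the group $G$ of real or complex points of a simply connected, almost simple algebraic group. By Monod \cite{MonodVT}, the restriction $H^q_{cb}(G)\to H^q_b(\Gamma)$ is then an isomorphism for $q<2r$, and Theorem~\ref{thMain} applies.

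A connected Lie group has the same continuous bounded cohomology as its quotient by the amenable radical \cite{MonodBook}. This quotient is semisimple with trivial center.
\end{proof}

\section{Conclusion}
We have shown that the continuous bounded cohomology of a connected semisimple Lie group with finite center is finite dimensional and vanishes above the dimension of the symmetric space, see Theorem~\ref{thMain}. The center of mass of Definition~\ref{defCoM} reduces the problem to tuples near a flat, and each class of singular flats then contributes a finite dimensional obstruction. These obstructions vanish in high degree. For $\SL_3(\bR)$, they vanish in all degrees not covered by earlier work, which gives Monod's conjecture for this group (Corollary~\ref{corSL3}).

\end{document}
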